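# One L² form is enough: fibrations, ends and cubical actions of Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A noncompact Kähler manifold of bounded geometry with one nonzero square-integrable holomorphic 1-form maps properly onto a Riemann surface, apart from an explicit two-ended exception. No second form and no exactness is assumed. This gives the Bochner–Hartogs dichotomy without any hyperbolicity hypothesis, and shows that linear growth of the first Betti number in finite covers always comes from a fibration. We then study two-ended coverings and obtain a factorization theorem for all actions of Kähler groups on complete CAT(0) cube complexes. Finally, we prove Cornulier's conjecture on Property FW for irreducible lattices in semisimple groups with finite centre.

## 1. Results

Manifolds and coverings are connected. A Kähler manifold has *bounded geometry* if every point is the centre of a holomorphic chart on the unit ball in which the metric is uniformly comparable to the Euclidean metric, with uniformly bounded first and second derivatives. Such a manifold is complete. Coverings of compact Kähler manifolds are examples.

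We say that $X$ *fibers* if it admits a proper holomorphic map onto a Riemann surface. By Stein factorization we always take the fibers connected. Let $\mathcal H(X)$ be the space of $L^2$ holomorphic 1-forms.

### One form

Gromov [Gr] and Arapura–Bressler–Ramachandran [ABR] obtained fibrations from two $L^2$ holomorphic forms with exact real parts. The strongest general version I know is due to Napier and Ramachandran [NR3, Cor. 0.3]. It requires two independent closed holomorphic forms, one in $L^2$ and the other bounded with exact real part.

**Theorem A.** *Let $X$ be a noncompact Kähler manifold of bounded geometry with $\mathcal H(X)\neq0$. Then either $X$ fibers, or $X$ has exactly two ends, both hyperbolic, and $\mathcal H(X)=\mathbb C\,\partial u$ for a proper pluriharmonic function $u:X\to(0,1)$.*

The exception occurs in a slab of Cousin's example. Give $\{0<\operatorname{Re}z<1\}\times\mathbb C$ the product of the Poincaré and Euclidean metrics. Divide by a lattice in $i\mathbb R\times\mathbb C$ with dense projection to $i\mathbb R$. Then $dz$ is in $L^2$, but all holomorphic functions are constant.

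The next statement was known when $X$ is weakly 1-complete or hyperbolic. The hyperbolic case is the main theorem of [NR4], which also surveys the earlier work.

**Theorem B.** *A one-ended Kähler manifold of bounded geometry fibers if and only if $H^1_c(X,\mathcal O)\ne0$.*

Because Theorem A needs no exactness, it also applies to limits of arbitrary finite covers.

**Theorem C.** *Given a compact Kähler manifold $M$ and $\varepsilon>0$, there is a constant $C$ with the following property. Every covering $M'\to M$ of finite degree $d\ge C$ with $b_1(M')\ge\varepsilon d$ fibers over a curve of genus $g$, where $2g\ge b_1(M')-C$.*

### Two ends

Let $M$ be compact Kähler and $G=\pi_1(M)$. Coverings with at least three filtered ends fiber [DG, NR2]. Two ends do not suffice, but they are very restrictive.

**Theorem D.** *If $X=H\backslash\widetilde M$ has at least two ends, then at least one of the following holds:*

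* *(a) $X$ fibers;*
* *(b) $H$ is normal in a finite-index subgroup $G_1<G$, with $G_1/H\cong\mathbb Z$;*
* *(c) $H$ is finitely generated and has only finitely many double cosets in $G$.*

I do not know whether (c) can be omitted. It can be omitted in the application to cube complexes.

Delzant and Py [DP, Thm. A], following [DG], proved a factorization theorem for essential actions on irreducible, finite-dimensional, locally finite CAT(0) cube complexes with no invariant flat and no fixed point at infinity. We assume only that the complex is complete. By [Le], this means that it has no infinite ascending chain of cubes. All finite-dimensional complexes and all locally finite complexes are complete.

**Theorem E.** *Let $G$ act on a complete CAT(0) cube complex $Z$. There are a finite Galois cover $M_0\to M$ and holomorphic surjections $M_0\to\Sigma_j$ onto curves of genus at least two, $1\le j\le r$ with $r\ge0$, such that the kernel of*
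$$\pi_1(M_0)\to\pi_1(\operatorname{Alb}M_0)\times\pi_1(\Sigma_1)\times\dots\times\pi_1(\Sigma_r)$$
*is normal in $G$ and fixes a point of $Z$.*

**Corollary.** *A Kähler group acts on some complete CAT(0) cube complex*

1. *without a fixed point if and only if it has virtually positive first Betti number;*
2. *with finite stabilizers if and only if a finite-index subgroup maps with finite kernel to a product of closed orientable surface groups.*

The "only if" directions follow from Theorem E. For the converses, induce the standard actions from the finite-index subgroup.

A finitely generated group has *Property FW* if all its infinite Schreier graphs are one-ended. Equivalently, all its actions on CAT(0) cube complexes have fixed points. Cornulier conjectured FW for irreducible higher-rank lattices [Co1, Co2]. He proved it when one factor has Property (T), and for some non-uniform lattices such as $\mathrm{SL}_2(\mathbb Z[\sqrt2])$. He noted that in the Hermitian case the work of Napier and Ramachandran leaves only two-ended Schreier graphs to exclude. The fixed point property was also known for finite-dimensional complexes [CFI] and for solvable hyperplane stabilizers [Zh]. Uniform lattices in $\mathrm{PSL}_2(\mathbb R)^2$ are among the open cases listed in [Zh].

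**Theorem F.** *Every irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and at least two simple factors has Property FW.*

## 2. Preliminaries

The Kähler statements are trivial in dimension one. In §§2–5, $(X,\omega)$ is Kähler of bounded geometry and dimension $n\ge2$, unless stated otherwise. Fix $o\in X$. Let $\Delta=\operatorname{div}\nabla$, and normalize the trace of $(1,1)$-forms by $\operatorname{tr}(i\partial\bar\partial\varphi)=\Delta\varphi$.

We use three theorems of Napier and Ramachandran for noncompact $X$.

* **(K1)** [NR2; NR3, Thm. 3.5] Suppose $K$ is compact, $X\setminus K$ has no relatively compact component, and its preimage in the universal cover has at least three components. Then $X$ fibers. In particular, three ends suffice.
* **(K2)** [NR4, Thm. 5.4] If $X$ has at least two ends and does not fiber, the Green function tends to zero along every hyperbolic end.
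* **(K3)** [NR4, Lemma 5.5] If a covering of $X$ fibers, so does $X$.

We also use the following standard facts. Harmonic $L^2$ forms are closed (Gaffney). Hence elements of $\mathcal H(X)$ are closed, and they are bounded by the mean value inequality. Interior elliptic estimates give
$$|\nabla\varphi(x)|^2\le C\int_{B(x,1)}|\nabla\varphi|^2+C\sup_{B(x,1)}|\Delta\varphi|^2.\tag{1}$$

By Lelong's inequality, a closed analytic hypersurface of $B(x,1)$ through $x$ has volume bounded below uniformly. So for each $V$ there is $R$ such that, in any closed hypersurface of $B(x,R)$ of volume at most $V$, the connected component through $x$ is compact.

Say that $\varphi$ has *linear energy* if $\int_{B(o,R)}|\nabla\varphi|^2=O(R)$. Let $\chi_R$ be the usual cutoff, equal to $1$ on $B(o,R)$ and $0$ off $B(o,2R)$, with $|\nabla\chi_R|\le1/R$. Linear energy implies
$$\big\|\,|\nabla\chi_R|\,|\nabla\varphi|\,\big\|_2\longrightarrow0.\tag{2}$$

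If $f\in C_c^\infty$ and $\int f=0$, then $\Delta v=f$ has a bounded solution of finite energy. Indeed, by the Poincaré inequality, $\frac12\|\nabla v\|_2^2+\int fv$ has a minimizer. Truncating it at $\pm\max_{\operatorname{supp}f}|v|$ gives a bounded minimizer.

**Lemma 1.** *Let $F\subset X$ be a compact connected smooth complex hypersurface. Suppose that a closed holomorphic 1-form, defined and nowhere zero near $F$, restricts to zero on $F$. Then $X$ fibers with $F$ as a regular fiber. Here $X$ may be compact.*

*Proof.* We adapt the proof of [NR4, Lemma 5.5]. The form is exact on a tubular neighborhood of $F$. So $F$ is the central fiber of a proper holomorphic submersion $p:U\to\mathbb D$ with connected fibers.

Remove the fibers over three nonzero points $z_j$ to get a manifold $Y$. Add to $\omega$ the pullback of a nonnegative form that vanishes near $\partial\mathbb D$ and equals $i\,dz\wedge d\bar z/|z-z_j|^2$ near $z_j$. In the coordinate $\log(z-z_j)$ one sees that $Y$ has bounded geometry. It has at least three ends, so (K1) gives a fibration $q:Y\to\Sigma$.

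Since $\Sigma$ is noncompact, $q=\phi\circ p$ on $U\cap Y$, with $\phi$ nonconstant and holomorphic. Each $p^{-1}(z)$ is open and closed in the connected fiber $q^{-1}(\phi(z))$, so the two are equal. Thus $\phi$ is injective. As $q$ is proper, $\phi(z)\to\infty$ when $z\to z_j$. Filling in these three punctures extends $q$ to a fibration of $X$. ∎

The next lemma is classical; compare [NR1, §2]. A sequence tending to infinity is *regular* if the Green function tends to zero along it. Every hyperbolic end contains a regular sequence.

**Lemma 2.** *Let $X$ be as above, or any covering of a compact Riemannian manifold. Suppose the complement of a smooth compact domain has components $E_1,\dots,E_m$, all unbounded, with $m\ge2$. Order them so that $E_1$ is parabolic if any of them is. Then there is a nonconstant harmonic function $u$ of linear energy as follows.*

* *If all $E_j$ are hyperbolic, $u$ has finite energy. Along regular sequences it tends to $1$ in $E_1$ and to $0$ elsewhere.*
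* *If $E_1$ is parabolic and $X$ is hyperbolic, $u\to+\infty$ along $E_1$. Off $E_1$ it is bounded and tends to $0$ along regular sequences.*
* *If $X$ is parabolic, $u\to+\infty$ along $E_1$ and $u\to-\infty$ along the other $E_j$.*

*Proof.* By Nakai's theorem (see [NR1]), each parabolic $E_j$ has a proper harmonic function $e_j:\overline E_j\to[0,\infty)$ vanishing on $\partial E_j$. Its flux through level sets is a positive constant, so it has linear energy by [NR4, Lemma 4.2].

Choose a smooth $w$ which, outside a compact set, equals $1$, $e_1$, $e_1$ on $E_1$ in the three respective cases. On the other $E_j$ let it equal $0$, $0$, $-ce_j$, where $c>0$ is chosen so that $\int\Delta w=0$. Put $u=w-v$, where $v$ is a bounded finite-energy solution of $\Delta v=\Delta w$. In the first two cases take the solution given by the Green function. ∎

## 3. A potential for an L² form

We solve $i\partial\bar\partial\rho=i\theta\wedge\bar\theta$ by solving its trace, an idea going back to Mok–Siu–Yau [MSY]. Bounding a gradient by a flux is Sullivan's idea; see [NR4, Lemma 4.2].

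**Proposition 3.** *Let $X$ be noncompact and let $\tau$ be smooth, real, bounded and integrable. Then $\Delta\rho=\tau$ has a smooth solution of linear energy.*

*Proof.* Put $\rho_\epsilon=-(\epsilon-\Delta)^{-1}\tau\in W^{1,2}$. The operator $\epsilon(\epsilon-\Delta)^{-1}$ contracts both $L^1$ and $L^\infty$. Hence $\Delta\rho_\epsilon=\tau+\epsilon\rho_\epsilon$ has $L^1$ and $L^\infty$ norms at most some $A$ independent of $\epsilon$. Since $\rho_\epsilon$ and $\Delta\rho_\epsilon$ are bounded, $m_\epsilon=\sup|\nabla\rho_\epsilon|$ is finite.

For $a<b$, let $\eta(t)=\int_0^t\mathbf 1_{(a,b)}$. Testing against $\eta(\rho_\epsilon)\in W^{1,2}$ gives
$$\int_{\{a<\rho_\epsilon<b\}}|\nabla\rho_\epsilon|^2=-\int\eta(\rho_\epsilon)\Delta\rho_\epsilon\le A(b-a).\tag{3}$$
The oscillation of $\rho_\epsilon$ on a unit ball is at most $2m_\epsilon$. So (1) and (3) give
$$m_\epsilon^2\le2CAm_\epsilon+CA^2.$$
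Thus $m_\epsilon\le m$ for a constant $m$. Applying (3) again gives $\int_{B(o,R)}|\nabla\rho_\epsilon|^2\le2AmR$.

The functions $\epsilon\rho_\epsilon$ are $\epsilon m$-Lipschitz and bounded in $L^1$. As $X$ has infinite volume, they tend to zero locally uniformly as $\epsilon\to0$. A subsequential limit of $\rho_\epsilon-\rho_\epsilon(o)$ is the required solution. ∎

**Proposition 4.** *Let $\theta\in\mathcal H(X)$ and $T=i\theta\wedge\bar\theta$. If a real function $\rho$ has linear energy and $\Delta\rho=\operatorname{tr}T$, then*
$$i\partial\bar\partial\rho=T\qquad\text{and}\qquad\partial\rho\wedge\theta=0.$$

*Proof.* The form $T$ is closed and lies in $L^2$, and $T\wedge T=0$. The real closed $(1,1)$-form $\sigma=i\partial\bar\partial\rho-T$ has trace zero. Therefore, with $c>0$ depending only on $n$,
$$-c|\sigma|^2\omega^n=\sigma^2\wedge\omega^{n-2}=i\partial\bar\partial\rho\wedge(\sigma-T)\wedge\omega^{n-2}.$$
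Multiply by $\chi_R^2$ and apply Stokes' theorem:
$$\|\chi_R\sigma\|_2^2\le C\big\|\,|\nabla\chi_R|\,|\nabla\rho|\,\big\|_2\,\big(\|\chi_R\sigma\|_2+\|T\|_2\big).$$
By (2), $\sigma=0$.

Now let $f(t)=\sqrt{1+t^2}$. Since $i\partial\bar\partial\rho\wedge T=0$,
$$i\partial\bar\partial f(\rho)\wedge T=f''(\rho)\,i\partial\rho\wedge\bar\partial\rho\wedge T.$$
Using Stokes' theorem and $|f'|\le1$,
$$\int\chi_Rf''(\rho)\,|\partial\rho\wedge\theta|^2\le C\big\|\,|\nabla\chi_R|\,|\nabla\rho|\,\big\|_2\,\|T\|_2\longrightarrow0.$$
As $f''>0$, the second identity follows. ∎

The case $\theta=0$ is the Gromov–Li observation that harmonic functions of linear energy are pluriharmonic.

**Corollary 5.** *Suppose $X$ has at least two ends and does not fiber. Then it has exactly two ends, and there is a proper pluriharmonic surjection $u:X\to I$, where $I$ is $(0,1)$, $(0,\infty)$ or $\mathbb R$. If both ends are hyperbolic, then $I=(0,1)$ and $u$ has finite energy. The regular levels of $u$ are connected, and $\pi_1(X)$ is finitely generated.*

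*Proof.* By (K1) there are two ends. By (K2), the function of Lemma 2 tends to the two endpoints of $I$ along them. By the maximum principle it maps $X$ properly onto $I$. It is pluriharmonic by Proposition 4.

Let $L$ be a regular level. Its complement has no relatively compact component, by the maximum principle. By (K1), its preimage $\widetilde L$ divides the universal cover into exactly two components. Mayer–Vietoris shows that $\widetilde L$ is connected. So $L$ is connected and $\pi_1(L)\to\pi_1(X)$ is onto. ∎

## 4. Proof of Theorem A

Assume that $X$ is noncompact and does not fiber. For $0\ne\theta\in\mathcal H(X)$, put $X^*=\{\theta\ne0\}$. A *leaf* means a leaf of $\ker\theta$ in $X^*$.

**Step 1. A holomorphic function $k$ on $X^*$ that is constant on leaves is constant.**

This is a variant of Gromov's finite-volume argument; compare [NR3, §1]. Suppose $k$ is nonconstant, and write $dk=h\theta$. Then $h$ is holomorphic and constant on leaves. On $X'=\{h\ne0\}\subset X^*$, Fubini's theorem gives
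$$\int_{\mathbb C}\Big(\int_{X'\cap k^{-1}(w)}|h|^{-2}\omega^{n-1}\Big)\,i\,dw\wedge d\bar w=\int_{X'}i\theta\wedge\bar\theta\wedge\omega^{n-1}<\infty.$$
So uncountably many leaves in $X'$ have finite volume. They are closed in $X^*$. By Bishop's extension theorem [Bi] their closures in $X$ are analytic, and by Lelong's inequality these closures are compact.

Cover $X$ by countably many balls on which $\theta=df$. Suppose one of these closures meets $\{\theta=0\}$ in such a ball. Then the leaf contains a component of $f^{-1}(c)\cap X^*$ for a critical value $c$ of $f$. There are only countably many such components. Hence some leaf is compact, and Lemma 1 gives a contradiction.

**Step 2. Some nonzero multiple of $\theta$ has exact real part.**

Take $\rho$ from Propositions 3 and 4. Locally on $X^*$, write $\theta=dz$. Then $\rho$ is a function of $z$ alone and $\rho_{z\bar z}=1$. Since $z$ is unique up to an additive constant, the functions
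$$g=\rho_z,\qquad k=\rho_{zz}$$
are globally defined on $X^*$ and constant on leaves. Moreover $k_{\bar z}=(\rho_{z\bar z})_z=0$, so $k$ is holomorphic. By Step 1 it is constant.

Thus $k\theta+\bar\theta=dg$ on $X^*$. Since $\pi_1(X^*)\to\pi_1(X)$ is onto, the closed form $k\theta+\bar\theta$ is exact on $X$. Its real and imaginary parts are the real parts of $(k+1)\theta$ and $-i(k-1)\theta$. At least one of these multiples is nonzero.

**Step 3. $\mathcal H(X)$ is one-dimensional.**

Let $V\subset\mathcal H(X)$ be the real subspace of forms with exact real part. A form in $V\cap iV$ has a holomorphic primitive, so $V\cap iV=0$ by Step 1.

Suppose $\theta_1,\theta_2\in V$ are independent over $\mathbb R$. Step 2 gives $(a+ib)(\theta_1+i\theta_2)\in V$ for some $a+ib\ne0$. Then $b\theta_1+a\theta_2\in V\cap iV=0$, a contradiction.

So $\dim_{\mathbb R}V=1$, and $\mathcal H(X)=\mathbb C\,\partial u$ for a real pluriharmonic $u$ of finite energy. By Proposition 4, every real harmonic function of finite energy has the form $au+b$.

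**Step 4. Some regular level of $u$ has a compact component.**

This is a length–area argument. Fix a nondegenerate compact interval $J\subset u(X)$. Choose a nonzero smooth $\varphi$ supported in the interior of $J$ with $\int\varphi'(u)|\nabla u|^2=0$.

The component of $d(\varphi\circ u)$ orthogonal to $dC_c^\infty$ is the differential of a finite-energy harmonic function. It is therefore a multiple of $du$, and it vanishes by the choice of $\varphi$. Hence there are functions $w_j$, each equal to $\varphi\circ u$ outside a compact set, with $\|\nabla w_j\|_2\to0$.

Take a maximal 1-separated set $\mathcal N\ni o$, and join its points when their distance is at most 3. This graph is connected and has bounded degree. For $x\in\mathcal N$, let $\bar w_j(x)$ be the mean of $w_j$ on $B(x,1)$, and put
$$e_j(x)=\max_{y\sim x}|\bar w_j(x)-\bar w_j(y)|,\qquad\delta(x)=\operatorname{osc}_{B(x,1)}u.$$
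The local Poincaré inequality gives $\|e_j\|_{\ell^2}\to0$, and (1) gives $\delta\in\ell^2$.

Suppose all components of all regular levels are noncompact. For each regular $t\in J$ there is then an infinite simple path $x_0,x_1,\dots$ in $\mathcal N$ with $t\in u(B(x_i,1))$ for all $i$. We may take $x_0$ in a fixed finite set, because $J$ lies in the image of a fixed ball. Along this path $\bar w_j(x_i)\to\varphi(t)$. So, uniformly in $t$,
$$|\varphi(t)-\bar w_j(o)|\le o(1)+\sum_{x:\ t\in u(B(x,1))}e_j(x).$$
Integrating over $t$ gives
$$\int_J|\varphi(t)-\bar w_j(o)|\,dt\le o(1)+\|\delta\|_{\ell^2}\|e_j\|_{\ell^2}\longrightarrow0.$$
This is impossible, since $\varphi$ is not constant on $J$.

**Step 5. Conclusion.**

Let $L$ be such a compact component. If $L$ does not separate $X$, the infinite cyclic cover dual to $L$ has infinitely many ends, because $X$ is noncompact. This contradicts (K1) and (K3). So $L$ separates, and both sides are unbounded by the maximum principle.

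The flux of $\nabla u$ through $L$ is nonzero. A finite-energy harmonic function has zero flux into a parabolic end, so both sides are hyperbolic. Corollary 5 shows that $X$ has exactly two ends, and gives a proper pluriharmonic function $X\to(0,1)$ of finite energy. By Step 3 it equals $au+b$. ∎

## 5. Proofs of Theorems B and C

**Proof of Theorem B.** If $X$ fibers, then $H^1_c(X,\mathcal O)\ne0$, since the pullback of a meromorphic function with one pole violates Hartogs extension.

Suppose $X$ does not fiber. Then $\mathcal H(X)=0$ by Theorem A. For one-ended hyperbolic $X$, this implies $H^1_c(X,\mathcal O)=0$ by [NR4, Thm. 3.3(c)]. So assume $X$ is parabolic.

Let $\alpha$ be a smooth, compactly supported, $\bar\partial$-closed $(0,1)$-form. The function $\operatorname{tr}(i\partial\alpha)$ has integral zero, so it equals $\Delta\beta$ for a bounded $\beta$ of finite energy. Then $\gamma=\alpha-\bar\partial\beta$ is in $L^2$ and is killed by $\bar\partial$ and $\bar\partial^*$. Hence $\bar\gamma\in\mathcal H(X)=0$, and $\bar\partial\beta=\alpha$.

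The function $\beta$ is holomorphic on the unbounded component $E$ of $X\setminus\operatorname{supp}\alpha$, and $X\setminus E$ is compact. It suffices to show that $\beta$ is constant on $E$. Suppose it is not.

Choose a smooth $\psi\ge0$ supported in $E$ and equal to $1$ outside a compact set. For $z\in\beta(E)$, the function $w=\log(|\beta-z|^2+\epsilon)$ is subharmonic on $E$ and has finite energy. Parabolicity provides compactly supported cutoffs, eventually equal to $1$ on each compact set, whose energies tend to zero. Integrating by parts with them gives
$$\int\psi\,\Delta w\le\int w\,\Delta\psi.$$
Let $\epsilon\to0$. The Poincaré–Lelong formula yields
$$\int_{E\cap\beta^{-1}(z)}\psi\,\omega^{n-1}\le C\int\log|\beta-z|\,\Delta\psi.$$
The right side is bounded independently of $z$. Indeed, the plurisubharmonic functions $\log|\beta-z|$ are uniformly bounded above, and no sequence of them tends locally uniformly to $-\infty$. So they are bounded in $L^1_{\rm loc}(E)$.

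By Lelong's inequality, the component of a fiber of $\beta$ through any sufficiently distant point is compact. Choose such a point over a regular value. Lemma 1, applied to $d\beta$, shows that $X$ fibers, a contradiction. ∎

**Proof of Theorem C.** Suppose that for each $j$ a cover $M_j$, of degree $d_j$, is a counterexample with $C=j$.

For a covering $Y\to M$, put $K_Y=\sum|\theta_i|^2$, summing over an orthonormal basis of $\mathcal H(Y)$. Then $\int K_Y=\dim\mathcal H(Y)$. In a unitary frame $(e_a)$ at $y$,
$$K_Y(y)=\sum_a\sup_{\|\theta\|_2\le1}|\theta(e_a)|^2.\tag{4}$$
In particular, $K_Y$ is bounded independently of $Y$.

For fixed $R\ge1$ and large $j$, every $R$-ball in $M_j$ has volume at least $cR$, where $c>0$ depends only on $M$. Hence
$$\int_{M_j}\Big(\int_{B(x,R)}K_{M_j}\Big)dx\ge cR\,\varepsilon d_j/2.$$
Fixing $R$ large enough, we find points $x_j$ with $\int_{B(x_j,R)}K_{M_j}\ge2$. After enlarging $R$, we may assume all $x_j$ lie over one point of $M$.

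A subsequence of the pointed coverings converges to an infinite covering $X$: balls of any fixed radius about the base points are eventually isomorphic over $M$. By (4) and Montel's theorem, $\limsup K_{M_j}\le K_X$ pointwise. Thus $\dim\mathcal H(X)\ge2$, and $X$ fibers by Theorem A.

A neighborhood of a regular fiber $F$ embeds in $M_j$ for large $j$. By Lemma 1, $M_j$ fibers over a curve of some genus $g_j$, with $F$ as a regular fiber. A holomorphic 1-form on $M_j$ that restricts to zero on $F$ is pulled back from the base. So $b_1(M_j)\le2g_j+b_1(F)$, a contradiction for large $j$. ∎

## 6. Two-ended coverings

We regard maps on coverings of $M$ also as maps on $\widetilde M$. The key observation is that level sets coming from two coverings must cross unless they are parallel.

**Lemma 6.** *Let $X=H\backslash\widetilde M$ have two ends and not fiber, and let $u:X\to I$ be as in Corollary 5. Let $q:H'\backslash\widetilde M\to W$ be a proper pluriharmonic map onto an open interval, or a proper holomorphic map onto an open Riemann surface. Then either $(u,q):\widetilde M\to I\times W$ is onto, or $W$ is an interval and $q=au+b$.*

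*Proof.* The covering $Y=(H\cap H')\backslash\widetilde M$ is a component of the fiber product of the two coverings. So $\Phi=(u,q):Y\to I\times W$ is proper. By (K3), $Y$ does not fiber.

Suppose $\Phi$ is not onto. Its image is closed, so it misses an open set. Define a closed form
$$\eta=\begin{cases}d^cu\wedge d^cq\wedge\omega^{n-2}&\text{if $W$ is an interval,}\\ d^cu\wedge\omega^{n-2}&\text{if $W$ is a surface.}\end{cases}$$
For a compactly supported top-degree form $\tau$ on $I\times W$, Stokes' theorem shows that $\int_Y\Phi^*\tau\wedge\eta$ depends only on $\int\tau$. We can support $\tau$ off the image, so this integral always vanishes.

For $\tau\ge0$ the integrand has constant sign. It is nonzero wherever $\tau\circ\Phi\ne0$ and $\partial u\wedge\partial q\ne0$. Hence $\partial u\wedge\partial q\equiv0$.

If $W$ is a surface, then $u$ is constant on each component of a regular fiber of $q$ in $Y$. That component is compact by properness, contradicting Lemma 1.

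If $W$ is an interval and $du\wedge dq\not\equiv0$, then $\Phi$ has a nonempty regular fiber. Its components are compact and have tangent space $\ker\partial u$, again contradicting Lemma 1. So $du\wedge dq\equiv0$. Near a regular point of $u$ we have $q=f(u)$, and harmonicity forces $f''=0$. Analytic continuation gives $q=au+b$. ∎

**Proof of Theorem D.** Assume $X$ does not fiber. By Corollary 5 we have $u:X\to I$, and $H$ is finitely generated. Define subgroups
$$H\subset S_0=\{g:u\circ g=u\}\subset S=\{g:u\circ g\in\mathbb Ru+\mathbb R\}.$$

Fix $t\in I$ and a compact $K\subset\widetilde M$ with $HK=u^{-1}(t)$. If $g\notin S$, Lemma 6 applied to $q=u\circ g$ gives a point $x$ with $u(x)=u(gx)=t$. Therefore $g\in HPH$, where $P=\{p\in G:pK\cap K\ne\emptyset\}$ is finite. So
$$G=S\cup HPH,$$
and (c) holds if $[S:H]<\infty$.

Suppose $[S:H]=\infty$. By properness, $\{Hg:u(gx)\in J\}$ is finite for each $x$ and each compact $J\subset I$. Hence $[S_0:H]<\infty$, and $S/S_0$ is an infinite group of affine maps of $I$ with closed discrete orbits and finite stabilizers. So either $I=\mathbb R$ and this group contains a nontrivial translation, or $I=(0,\infty)$ and it contains a nontrivial dilation.

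Let $s\in S$ represent that element. The group $S_0$ is finitely generated, so it has finitely many subgroups of each finite index. After replacing $s$ by a power, $s$ normalizes $H$. Put $G_1=\langle H,s\rangle$. Then $G_1/H\cong\mathbb Z$ acts cocompactly on $I$, hence on $X$. So $G_1$ has finite index and (b) holds. ∎

We record that **if neither (a) nor (b) holds, then $[S:H]<\infty$.**

The next fact is known (compare [DG, DP]); we include a proof.

**Lemma 7.** *If an infinite covering $H\backslash\widetilde M$ fibers, then $H$ contains the kernel of $\pi_1(M_1)\to\pi_1(\Sigma)$ for some fibration $M_1\to\Sigma$ of a finite cover of $M$, where $\Sigma$ has positive genus.*

*Proof.* Let $N\subset H$ be the image of the fundamental group of a regular fiber. That fiber lifts to $\widehat X=N\backslash\widetilde M$, so Lemma 1 gives a fibration $\widehat X\to\widehat\Sigma$. Its regular fibers are isotopic. So they have equal volume, and their fundamental groups surject onto $N$. In particular $\widehat\Sigma$ is simply connected. It is also noncompact.

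By Lelong's inequality, each regular fiber is covered by a bounded number of small convex balls. Hence $\pi_1(\widehat X)$ is generated at every base point by loops of uniformly bounded length. Every conjugate of $N$ is therefore generated by a subset of one fixed finite set. So the normalizer $G_1$ of $N$ has finite index.

The group $G_1/N$ permutes the fibers, which are the maximal compact connected analytic subsets of $\widehat X$. It acts properly discontinuously and cocompactly on $\widehat\Sigma$. It is thus finite-by-(cocompact Fuchsian or crystallographic), and so has a torsion-free subgroup of finite index. Dividing $\widehat X\to\widehat\Sigma$ by that subgroup gives $M_1\to\Sigma$. ∎

## 7. Proof of Theorem E

Fix a vertex $v\in Z$ and a point $x_0\in\widetilde M$. Since $G$ is finitely generated, only finitely many orbits of hyperplanes separate points of $Gv$.

Let $\mathfrak h$ be a halfspace with stabilizer $H$. Call $\mathfrak h$, and its hyperplane, *essential* if both $\{g:gv\in\mathfrak h\}$ and its complement contain infinitely many cosets $Hg$.

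**Step 1. Inessential hyperplanes.** If $\{g:gv\in\mathfrak h\}$ consists of $k<\infty$ cosets, then each point of $Gv$ lies in exactly $k$ translates of $\mathfrak h$. Hence there is $C_0$ such that any two points of $Gv$ are separated by at most $C_0$ inessential hyperplanes.

**Step 2. Essential hyperplanes.** Let $\mathfrak h$ be essential. Say that $x\in\widetilde M$ is *deep in* $\mathfrak h$ if $gv\in\mathfrak h$ whenever $d(x,gx_0)\le\operatorname{diam}M$. The points deep in $\mathfrak h$ and those deep in its complement $\mathfrak h^*$ form disjoint open $H$-invariant sets.

The remaining points form a compact set modulo $H$. Indeed, for such a point $x$ and a nearby $gx_0$, the hyperplane of $g^{-1}\mathfrak h$ separates $v$ from one of a fixed finite set of vertices. This leaves finitely many choices for $Hg$.

Both deep sets are unbounded modulo $H$, so $H\backslash\widetilde M$ has at least two ends. Let $q_{\mathfrak h}$ be a fibration of it if there is one, and the function of Corollary 5 otherwise. This map is proper and open, with connected regular fibers. So it has one fiber entirely deep in $\mathfrak h$ and another entirely deep in $\mathfrak h^*$.

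Consequently, if $(q_{\mathfrak h},q_{\mathfrak k})$ is onto, all four intersections of the corresponding halfspaces meet $Gv$. The two hyperplanes then cross.

**Step 3. Every essential stabilizer satisfies (a) or (b) of Theorem D.** Suppose the stabilizer $H$ of $\mathfrak h$ does not. Put $u=q_{\mathfrak h}$, so that $[S:H]<\infty$.

Let $\mathfrak k$ be essential, with stabilizer $H'$. If $g^{-1}\mathfrak k$ does not cross $\mathfrak h$, then $q_{\mathfrak k}\circ g=au+b$ by Lemma 6 and Step 2. If this happens at all, translate $\mathfrak k$ so that it happens for $g=1$. All such $g$ then lie in $S$. Moreover $H'\subset S_0$, with finite index because $q_{\mathfrak k}$ is proper. Thus $[S:H']<\infty$, and only finitely many translates of $\mathfrak k$ fail to cross $\mathfrak h$.

So each translate of $\mathfrak h$ crosses all but at most $C_1$ essential hyperplanes, for some constant $C_1$. Choose infinitely many pairwise crossing translates of its hyperplane. Let $\mathfrak h_i$ be their sides not containing $v$, and put
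$$D_i=\{\text{halfspaces }\mathfrak k\supset\mathfrak h_i\text{ with }v\notin\mathfrak k\}.$$
Every member of $D_i$ separates $v$ from a fixed point of $Gv\cap\mathfrak h_i$ and does not cross $\mathfrak h_i$. Hence $|D_i|\le C_0+C_1$.

By the sunflower lemma we may assume $D_i\cap D_j=D$ for all $i\ne j$. Note that $\mathfrak h_i\notin D$. Choose $\mathfrak k_i\in D_i\setminus D$ maximal under inclusion.

Vertices of $Z$ correspond to the finite families of halfspaces not containing $v$ that intersect pairwise and are upward closed among such halfspaces. For every finite set $A$ of indices, $D\cup\{\mathfrak k_i:i\in A\}$ is such a family. These vertices span an infinite ascending chain of cubes, contradicting completeness.

**Step 4. Conclusion.** Take representatives $H_j$ of the finitely many conjugacy classes of essential stabilizers. By Step 3 and Lemma 7, each $H_j$ contains the kernel of a homomorphism defined on a finite-index subgroup $G_j$. This homomorphism either has free abelian image or is induced by a fibration onto a curve of genus at least two.

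Let $M_0$ correspond to a finite-index normal subgroup contained in all $G_j$. Pull these fibrations back to maps on $M_0$, precompose them with all deck transformations, and include the Albanese map.

The joint kernel $N$ on $\pi_1(M_0)$ is normal in $G$ and lies in every $H_j$. So it preserves every essential halfspace. By Step 1 the orbit $Nv$ is bounded, and its circumcentre is fixed by $N$. ∎

## 8. Proof of Theorem F

Property FW passes to quotients and extensions, and to and from finite-index subgroups [Co1]. So we may assume that the ambient group $\mathsf L$ has trivial centre, and we may replace the lattice $\Gamma$ by a commensurable one. By Margulis' theorem [Ma], $\Gamma$ is arithmetic.

### Uniform lattices

Take $\Gamma$ torsion-free. Write $\mathsf L=\mathsf L_1\times\mathsf L_2$ with both factors nontrivial, and let $Y_1\times Y_2$ be the symmetric space. If FW fails, some covering $X=H\backslash(Y_1\times Y_2)$ with $H<\Gamma$ has at least two ends. Let $u$ be the function of Lemma 2.

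**Step 1. The function $u$ splits.** Write $du=d_1u+d_2u$ according to the product. These projections are parallel and commute with the Hodge Laplacian, as in Matsushima's vanishing theorem. So $\alpha=d_1u$ is harmonic. Gaffney's cutoff estimate and (2) give
$$\|\chi_Rd\alpha\|_2^2+\|\chi_Rd^*\alpha\|_2^2\le C\big\|\,|\nabla\chi_R|\,|\alpha|\,\big\|_2^2\longrightarrow0.$$
Therefore $u=u_1(y_1)+u_2(y_2)$, with each $u_i$ harmonic on $Y_i$.

**Step 2. No slice parallel to a nontrivial factor has bounded image in $X$.** Otherwise $H\backslash\overline{H\mathsf A}$ is compact for a nontrivial connected normal subgroup $\mathsf A$. Its image in $\Gamma\backslash\mathsf L$ is closed, and it is dense by irreducibility. So $\mathsf L=\Gamma\,\overline{H\mathsf A}$. By Baire's theorem the subgroup $\overline{H\mathsf A}$ is open, hence equals $\mathsf L$. Then $X$ is compact, a contradiction.

**Step 3. $H$ acts cocompactly on each $Y_i$.** If $u$ had finite energy, (1) would give $|du|\to0$ at infinity. But if, say, $du_1(y_1)\ne0$, then $|du|$ is bounded below on $\{y_1\}\times Y_2$. This contradicts Step 2.

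So by Lemma 2, a sufficiently high level $L$ of $u$ is nonempty and compact. By Step 2, $u$ is not invariant under any nontrivial connected normal subgroup of $\mathsf L$. In particular both $u_i$ are nonconstant, hence are open maps to $\mathbb R$.

For $h\in H$, write $u_1\circ h=u_1+c(h)$ and $u_2\circ h=u_2-c(h)$. If $c=0$, then $u_1$ attains a maximum on $L$. This is impossible, since we can increase $u_1$ and decrease $u_2$ by the same small amount. So $c\ne0$, and both $u_i$ are onto $\mathbb R$. The preimage $\widetilde L$ therefore projects onto each $Y_i$, which proves the claim.

**Step 4. Conclusion.** We may regard $\Gamma$ as a subgroup of $\mathbf G(\mathbb Q)$, where $\mathbf G$ is semisimple and $\mathbf G(\mathbb R)^\circ\to\mathsf L$ is onto with compact kernel. By Godement's criterion, $\mathbf G(\mathbb Q)$ has no nontrivial unipotents. The Zariski closure of $H$ is defined over $\mathbb Q$, so it is reductive.

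By the Karpelevich–Mostow theorem, its image in $\mathsf L_i$ is stable under a Cartan involution, and so has a totally geodesic orbit in $Y_i$. By Step 3 that orbit is all of $Y_i$. Hence the projection of $H$ is Zariski dense in $\mathsf L_i$.

Let $P_i$ be the ordinary closure of this projection. By Zariski density, $P_i^\circ$ is normal in $\mathsf L_i$, hence semisimple. It preserves $du_i$, so it preserves $u_i$. By Step 3 it is trivial. Thus each $P_i$ is a uniform lattice in $\mathsf L_i$.

The infinite group $[P_1,P_1]\times1$ preserves $u$. Together with $H$ it generates a discrete group preserving $\widetilde L$. Since $H$ is cocompact on $\widetilde L$, it has finite index in that group. So $H\cap\mathsf L_1$ is infinite, contradicting irreducibility.

### Non-uniform lattices

Here FW is used in the following equivalent form [Co1]. If $\Gamma$ acts on a set $\Omega$ and $A\subset\Omega$ has $\ell(g)=|gA\triangle A|<\infty$ for all $g$, then $\ell$ is bounded. We need three facts [Co1, Co2]:

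* $\ell$ is subadditive;
* $\ell$ is bounded on distorted cyclic subgroups;
* $\ell$ is bounded on a subgroup if and only if that subgroup preserves a set differing finitely from $A$.

The theorem is known if some factor has Property (T) [Co2], so assume all simple factors have real rank one. We may take $\Gamma=\mathbf G(\mathcal O_k)$, where $\mathbf G$ is simply connected, absolutely almost simple and of rank one over a number field $k$. There are at least two archimedean places, so $\mathcal O_k^\times$ is infinite.

Unipotent elements of irreducible higher-rank lattices are distorted [LMR]. Since $\mathrm{SL}_2(\mathcal O_k)$ is boundedly generated by elementary matrices [MRS], it has FW. This is Cornulier's argument.

Let $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$ be the root decomposition over $k$, with $\mathfrak g_{\pm1}\ne0$. Put $\mathfrak u^\pm=\mathfrak g_{\pm1}\oplus\mathfrak g_{\pm2}$ and $U^\pm=\Gamma\cap\exp\mathfrak u^\pm$. Each $U^\pm$ is a finite product of cyclic unipotent subgroups, so it preserves a set $A^\pm$ differing finitely from $A$.

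*Claim. Each $p\in A^+\triangle A^-$ has a finite orbit under $U^+$ or under $U^-$.*

Let $h\in\mathfrak g_0$ act by $2j$ on $\mathfrak g_j$. By the graded Jacobson–Morozov theorem and the rank-one hypothesis, every nonzero $x\in\mathfrak g_1$ lies in an $\mathfrak{sl}_2$-triple $(x,h,y)$ with $y\in\mathfrak g_{-1}$. The same holds starting from a nonzero $y$. By $\mathfrak{sl}_2$ theory, $\operatorname{ad}x$ is injective on $\mathfrak g_{-1}$, and $\mathfrak g_{\pm1}$ generates $\mathfrak u^\pm$.

The elements $\xi\in\mathfrak u^\pm$ for which some positive power of $\exp\xi$ lies in the stabilizer $\Gamma_p$ form a Lie algebra over $\mathbb Q$, by Mal'cev's theory. Its largest $k$-subspace $\mathfrak v^\pm$ is a Lie algebra over $k$. If $\mathfrak v^\pm\supset\mathfrak g_{\pm1}$, then $\mathfrak v^\pm=\mathfrak u^\pm$ and $U^\pm p$ is finite. Suppose neither inclusion holds.

Let $y_1,\dots,y_r$ be a basis of $\mathfrak v^-\cap\mathfrak g_{-1}$. For a triple $(x,h,y)$, we have $y\notin\mathfrak v^-$ exactly when $h,[x,y_1],\dots,[x,y_r]$ are linearly independent. This is a nonempty Zariski-open condition on $x$. So there is a triple with $x\notin\mathfrak v^+$ and $y\notin\mathfrak v^-$.

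The corresponding homomorphism $\mathrm{SL}_2\to\mathbf G$ maps a finite-index subgroup of $\mathrm{SL}_2(\mathcal O_k)$ onto a subgroup $\Lambda<\Gamma$. This subgroup has FW, so it preserves a set $A'$ differing finitely from $A$. The point $p$ lies in one of the finite sets $A'\triangle A^\pm$, and that set is invariant under $\Lambda\cap U^\pm$. Hence $x\in\mathfrak v^+$ or $y\in\mathfrak v^-$. This contradiction proves the claim.

Partition $A^+\triangle A^-=F^+\sqcup F^-$ so that points of $F^\pm$ have finite $U^\pm$-orbits. The set
$$A^+\triangle F^+=A^-\triangle F^-$$
is preserved by finite-index subgroups of both $U^+$ and $U^-$. Any two such subgroups generate a finite-index subgroup of $\Gamma$, by the theorem of Raghunathan and Venkataramana [Ve]. So $\ell$ is bounded on $\Gamma$. ∎

## References

[ABR] D. Arapura, P. Bressler, M. Ramachandran, *On the fundamental group of a compact Kähler manifold*, Duke Math. J. 68 (1992).

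[Bi] E. Bishop, *Conditions for the analyticity of certain sets*, Michigan Math. J. 11 (1964).

[CFI] I. Chatterji, T. Fernós, A. Iozzi, *The median class and superrigidity of actions on CAT(0) cube complexes*, with an appendix by P.-E. Caprace, J. Topol. 9 (2016).

[Co1] Y. Cornulier, *Group actions with commensurated subsets, wallings and cubings*, arXiv:1302.5982.

[Co2] Y. Cornulier, *Irreducible lattices, invariant means, and commensurating actions*, Math. Z. 279 (2015).

[DG] T. Delzant, M. Gromov, *Cuts in Kähler groups*, Progr. Math. 248 (2005).

[DP] T. Delzant, P. Py, *Cubulable Kähler groups*, Geom. Topol. 23 (2019).

[Gr] M. Gromov, *Kähler hyperbolicity and L₂-Hodge theory*, J. Differential Geom. 33 (1991).

[Le] I. Leary, *A metric Kan–Thurston theorem*, J. Topol. 6 (2013), Appendix A.

[LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

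[Ma] G. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

[MRS] A. Morgan, A. Rapinchuk, B. Sury, *Bounded generation of SL₂ over rings of S-integers with infinitely many units*, Algebra Number Theory 12 (2018).

[MSY] N. Mok, Y.-T. Siu, S.-T. Yau, *The Poincaré–Lelong equation on complete Kähler manifolds*, Compositio Math. 44 (1981).

[NR1] T. Napier, M. Ramachandran, *Structure theorems for complete Kähler manifolds and applications to Lefschetz type theorems*, Geom. Funct. Anal. 5 (1995).

[NR2] T. Napier, M. Ramachandran, *Filtered ends, proper holomorphic mappings of Kähler manifolds to Riemann surfaces, and Kähler groups*, Geom. Funct. Anal. 17 (2008).

[NR3] T. Napier, M. Ramachandran, *L² Castelnuovo–de Franchis, the cup product lemma, and filtered ends of Kähler manifolds*, J. Topol. Anal. 1 (2009); arXiv:0711.1155.

[NR4] T. Napier, M. Ramachandran, *The Bochner–Hartogs dichotomy for bounded geometry hyperbolic Kähler manifolds*, Ann. Inst. Fourier 66 (2016); arXiv:1506.04328.

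[Ve] T. N. Venkataramana, *On systems of generators of arithmetic subgroups of higher rank groups*, Pacific J. Math. 166 (1994).

[Zh] S. Zhao, *On cube and Cremona rigidity for higher-rank lattices*, arXiv:2607.07940.
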